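\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\Q}}
\renewcommand{\O}{\mathcal O}
\newcommand{\oo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
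\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\B}{\mathbf B}
\newcommand{\bs}{\backslash}

\begin{document}
\title[On $p$-adic zeta values of totally imaginary fields]{On $p$-adic zeta values of \\ totally imaginary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $p$-adic Beilinson formula, up to sign, for the Dedekind zeta function of any number field that contains a CM field: at each negative integer, the $p$-adic $L$-function of Katz and Kings--Sprang is the product of the $p$-adic regulator, the rational number of Borel's theorem, and an explicit elementary factor. For a CM field and $p$ odd it follows that almost all of these values are nonzero.
\end{abstract}


\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{}
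\label{sec:setting}

Let $E$ be a number field of degree $2d$ that contains a CM field, with ring of integers $\O$, class number $h_E$ and discriminant $d_E$. We fix a prime $p$ and an embedding of $\Qbar \subset \C$ into $\C_p$. A \emph{CM type} of $E$ is the set $\Sigma$ of the embeddings $E \to \Qbar$ that lie above a given CM type of a CM subfield. Let $\Sigma_p$ (resp.\ $\overline\Sigma_p$) be the set of primes above $p$ induced by $\Sigma$ (resp.\ by its complement). We always suppose that $\Sigma$ is \emph{ordinary}, which means that these two sets are disjoint. Then $\O_\Sigma = \prod_{v \in \Sigma_p} \O_v$ has rank $d$ over $\Z_p$, and $\Sigma$ is the set of its $\Z_p$-algebra homomorphisms to $\C_p$.

Let $A$ be the abelian variety over $\Qbar$ with $A(\C) = \C^\Sigma/\O$. It has good reduction at the chosen place above $p$. Its invariant differentials that are integral at this place are generated, under $\O$ and the integral scalars, by a single form $\sum_\sigma \Omega_\sigma\, dz_\sigma$ (see Section \ref{sec:formal}). We put $\Omega = \prod_\sigma \Omega_\sigma$.

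The map $N_\Sigma = \prod_{\sigma \in \Sigma} \sigma$ sends units to roots of unity. Hence for sufficiently divisible $j > 0$ there is a Hecke character $\psi_j$ given by $\psi_j(\fb) = N_\Sigma(\alpha)^{j/h_E}$, where $\fb^{h_E} = (\alpha)$. For a fixed integer $n \ge 2$ we consider the algebraic numbers
\begin{align}
        \cL_j = \frac{(j-n)!^d \,(2\pi i)^{(n-1)d}}{\Omega^j}
        \sum_{0 \neq \fb \subset \O} \frac{N\fb^{\,n-1}}{\psi_j(\fb)}.
        \label{eq:Lj}
\end{align}
Throughout the paper, a limit over $j$ is taken in $\C_p$ along the sequence of factorials.

A $p$-adic $L$-function has been attached to $(E, \Sigma)$ by Katz \cite{Katz} when $E$ is a CM field, and by Kings and Sprang \cite{KS} in general (see also Colmez and Schneps \cite{CS}). Its value at the critical character $\chi_j = N^{n-1}\psi_j^{-1}$ is
\begin{align}
        \Omega_p^j \, \cL_j \prod_{v \in \Sigma_p} \bigl(1 - \chi_j(v)^{-1} Nv^{-1}\bigr)
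        \prod_{v \in \overline\Sigma_p} \bigl(1 - \chi_j(v)\bigr),
        \label{eq:interp}
\end{align}
where $\Omega_p$ is a $p$-adic unit. The characters $\chi_j$ converge to $N^{n-1}$, whereas $\psi_j(v)$ tends to $0$ for $v \in \Sigma_p$ and to $1$ for $v \in \overline\Sigma_p$. The value at the noncritical character $N^{n-1}$ is therefore
\begin{align}
        \zeta_\Sigma(1-n) = \prod_{v \in \overline\Sigma_p} (1 - Nv^{n-1}) \cdot \lim_j \cL_j.
        \label{eq:def-zeta}
\end{align}

\begin{rmk}
        In the literature \eqref{eq:interp} comes with a further nonzero elementary factor, which depends on conventions (a polarization, the different, an auxiliary conductor). We have removed it, and the reader may take \eqref{eq:def-zeta} as a definition. Our proof does not use the existence of the $p$-adic $L$-function, and it shows that the limit exists.
\end{rmk}

\subsection{}

By Borel \cite{Bor74} the space $K_{2n-1}(E) \otimes \Q$ has dimension $d$. Each $\sigma \in \Sigma$ gives a real regulator and a $p$-adic regulator on it; their normalization is fixed in Section \ref{sec:regulators}. Taking determinants on one and the same basis we obtain $R_\infty \in \R^\times$ and $R_\Sigma \in \C_p$. Let $\zeta_E^*(1-n)$ be the leading Taylor coefficient of the Dedekind zeta function at $1-n$. Borel's theorem states that $\zeta_E^*(1-n)/R_\infty$ is rational; see \cite{Bor77} and \cite[Theorem~9.12]{Burgos}. The $p$-adic Beilinson conjecture of Perrin-Riou \cite[4.2.2]{PR} predicts that the same rational number relates $\zeta_\Sigma(1-n)$ to $R_\Sigma$. Our main result confirms this.

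\begin{theorem}
        \label{thm:main}
        Let $E$ be a number field containing a CM field, and let $\Sigma$ be a CM type of $E$ that is ordinary at $p$. Then for every $n \ge 2$ we have
        \begin{align*}
                \zeta_\Sigma(1-n) = \pm \frac{1}{(n-1)!^d}
                \prod_{v \in \Sigma_p} (1 - Nv^{-n}) \prod_{v \in \overline\Sigma_p} (1 - Nv^{n-1})
                \cdot \frac{\zeta_E^*(1-n)}{R_\infty} \cdot R_\Sigma.
        \end{align*}
\end{theorem}

The prime $p$ may be $2$ or ramify in $E$, and no hypothesis of Leopoldt type is needed. We do not determine the sign. Nor do we settle the separate question whether $R_\Sigma$ is always nonzero; for a partial answer see Corollary \ref{cor:CM}.

\begin{rmk}
        For Dirichlet characters the $p$-adic Beilinson formula is due to Coleman \cite{Coleman} and Gros \cite{Gros}; see \cite{BBJR} for a discussion and for numerical evidence beyond the abelian case. Combined with the factorization theorem of Gross \cite{Gross}, it gives a formula of the above kind when $E$ is imaginary quadratic. Other noncritical values over imaginary quadratic fields are studied by Bannai and Kings \cite{BK}, and by Sano and Venjakob \cite{SV}. These results rest on explicit motivic classes of cyclotomic or elliptic origin, which have no known analogue over larger CM fields. For such fields the formulas of B\"uy\"ukboduk and Sakamoto \cite{BuSa}, which concern characters of finite order, depend on the conjectural Rubin--Stark elements. To our knowledge Theorem \ref{thm:main} is new for every $E$ that is abelian neither over $\Q$ nor over an imaginary quadratic field.
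\end{rmk}

\subsection{}

For a CM field one expects, as in \cite{Gross}, that on the cyclotomic line the function of Katz is a product of two Deligne--Ribet functions. Theorem \ref{thm:main} yields two properties that such a factorization would explain.

\begin{cor}
        \label{cor:CM}
        Let $E$ be a CM field.
        \begin{enumerate}
                \item Up to sign, $\zeta_\Sigma(1-n)$ is the same for all ordinary CM types $\Sigma$.
                \item If $p$ is odd, then $\zeta_\Sigma(1-n) \neq 0$ for all but finitely many $n \ge 2$.
        \end{enumerate}
\end{cor}

\begin{proof}
        Complex conjugation multiplies each real regulator by $(-1)^{n-1}$, so it acts on $K_{2n-1}(E) \otimes \Q$ by this sign. Hence the $p$-adic regulators at $\sigma$ and at $\overline\sigma$ agree up to sign. Conjugate primes have the same norm, and (1) follows.

        By Soul\'e \cite{Soule} we have $K_{2n-1}(E) \otimes \Q_p \cong H^1(\O[1/p], \Q_p(n))$. By Huber and Kings \cite{HK} the $p$-adic regulator at $v$ is the localization map to $H^1(E_v, \Q_p(n))$ followed by an isomorphism onto $E_v$. In view of the preceding paragraph, $R_\Sigma \neq 0$ unless some nonzero class is trivial at all $v \mid p$. By Poitou--Tate duality this would force $H^2(\O[1/p], \Q_p(1-n)) \neq 0$, which happens for only finitely many $n$ (Schneider \cite{Schneider}).
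\end{proof}

\subsection{}

No special element of $K$-theory is constructed in the proof. We work instead with a single homology class $\widehat Z$ of $\SL_n$, of degree $(2n-1)d$. There are three steps.
\begin{enumerate}
        \item The products over $\Sigma$ of the real and of the $p$-adic regulator classes lie on one rational line in cohomology, with coordinates $R_\infty$ and $R_\Sigma$ (Section \ref{sec:regulators}).
        \item The fundamental class of a congruence subgroup $\Gamma \subset \SL_n(\O)$ provides a chain whose boundary consists of solvable ``cusps''. Filling them gives $\widehat Z$, and the value of the real class on $\widehat Z$ is a quotient of two covolumes (Section \ref{sec:cycle}).
        \item On $\Gamma$ the $p$-adic class has a primitive, which comes from the coherent cohomology of $A^n$ (Sections \ref{sec:local}--\ref{sec:eis}). Its value on $\widehat Z$ is thus a sum over the cusps, and this sum is the limit of the $\cL_j$ (Sections \ref{sec:cusps}--\ref{sec:end}).
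\end{enumerate}

\subsection{}
\label{sec:notation}

The following notation is kept until the end. We set
\begin{align*}
        V = E^n, \quad L = \O^n, \quad g = nd, \quad m = (2n-1)d, \quad c = 1 + p^2.
\end{align*}
Note that $m > g \ge 2$. Let $G \subset \SL_n(\O_\Sigma)$ be the principal congruence subgroup of level $p^2$, and let $\Delta$ be its preimage in $\SL_n(\O_{(p)})$, where $\O_{(p)} = \O \otimes \Z_{(p)}$. Let $\Gamma \subset \SL_n(\O)$ be the principal congruence subgroup of level $p^2c^2$. It is neat and contained in $\Delta$. Group cohomology refers to abstract groups unless continuity is mentioned.

\section{Real and $p$-adic regulators}
\label{sec:regulators}

\subsection{}
\label{sec:trace-forms}

For a square matrix $\Theta$ of $1$-forms and $l \ge 2$ we put
\begin{align*}
        P_l(\Theta) = \frac{(l-1)!}{(2l-1)!} \tr(\Theta^{2l-1}).
\end{align*}
Even powers of $\Theta$ have trace zero, so that $P_l$ does not change when a scalar $1$-form is added to $\Theta$. It is additive on block diagonal matrices, and it vanishes on matrices of size less than $l$ (Amitsur--Levitzki). For the Maurer--Cartan form $\theta$ of $\SL_n$ we have in Lie algebra cohomology
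\begin{align}
        [P_n(\theta)] = \pm [\nu], \qquad
        \nu = \theta_{11} \wedge \dots \wedge \theta_{1n} \wedge \theta_{21} \wedge \dots \wedge \theta_{n1}.
        \label{eq:nu}
\end{align}
Indeed, on $\SU(n)$ the form $\nu$ is pulled back from a form of total mass $\pm(2\pi i)^n/(n-1)!$ on the sphere $S^{2n-1}$. Thus both classes are primitive, and by Bott's theorem both have period $\pm(2\pi i)^n$ on a generator of $\pi_{2n-1}(\SU(n))$. By induction on $n$, the form $\eta = P_2 \wedge \dots \wedge P_n$ is up to sign the standard integral volume form of $\SL_n$, and $\SU(n)$ has volume $\prod_{l=2}^n (2\pi)^l/(l-1)!$ for $|\eta|$.

\subsection{}

Let $\sigma \in \Sigma$ induce the prime $v$. On the space of positive hermitian matrices $h$ of size $N$, the form $(2\pi i)^{1-n} P_n(h^{-1}dh)$ is real, closed and invariant. Through $\sigma$ it defines a class $b_{\sigma,\infty} \in H^{2n-1}(\SL_N(\O_{(p)}), \R)$.

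For a compact $p$-adic Lie group, differentiation of locally analytic cochains embeds the cohomology in characteristic zero into Lie algebra cohomology, compatibly with products. For $\SL_N(\O_v)$ this is an isomorphism (Lazard; see \cite[Sect.~1]{HK}). Hence $P_n(\theta)$ defines through $\sigma$ a class $b_{\sigma,p} \in H^{2n-1}(\SL_N(\O_{(p)}), \C_p)$.

These classes are compatible with the increase of $N$. By the Hurewicz map they give linear forms $r_{\sigma,\infty}$ and $r_{\sigma,p}$ on $K_{2n-1}(\O_{(p)}) \otimes \Q = K_{2n-1}(E) \otimes \Q$. They are the Borel regulator and its $p$-adic analogue, both normalized by the Chern character. The main theorem of \cite{HK} says that $(n-1)!\, r_{\sigma,p}$ is the Bloch--Kato logarithm of the \'etale Chern class. For a basis $\alpha_1, \dots, \alpha_d$ we set
\begin{align*}
        R_\infty = \det(r_{\sigma,\infty}(\alpha_i)), \qquad R_\Sigma = \det(r_{\sigma,p}(\alpha_i)).
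\end{align*}

\begin{prop}
        \label{prop:line}
        There is a class $\kappa \in H^m(\SL(\O_{(p)}), \Q)$ such that
        \begin{align*}
                \prod_{\sigma \in \Sigma} b_{\sigma,\infty} = R_\infty\, \kappa
                \quad\text{and}\quad
                \prod_{\sigma \in \Sigma} b_{\sigma,p} = R_\Sigma\, \kappa.
        \end{align*}
\end{prop}

\begin{proof}
        By the Milnor--Moore theorem, $K_{2n-1}(\O_{(p)}) \otimes \Q$ is the space of indecomposables of degree $2n-1$ in the Hopf algebra $H_\bullet(\SL(\O_{(p)}), \Q)$. Let $\kappa_1, \dots, \kappa_d$ be the rational classes that are dual to the $\alpha_i$ and vanish on decomposables. The regulator classes are additive for block sums, so they also vanish on decomposables. Thus $b_{\sigma,*} = \sum_i r_{\sigma,*}(\alpha_i)\kappa_i$ for $* = \infty, p$. The degree is odd, and we can take $\kappa = \kappa_1 \cdots \kappa_d$.
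\end{proof}

\section{A cycle and its volume}
\label{sec:cycle}

\subsection{}

Let $X = X_n$ be the space of families $h = (h_\sigma)_{\sigma \in \Sigma}$ of positive hermitian forms of determinant $1$ on $\C^n$. For $2 \le l \le n$ put
\begin{align*}
        \omega_l = \bigwedge_{\sigma \in \Sigma} (2\pi i)^{1-l} P_l(h_\sigma^{-1} dh_\sigma).
\end{align*}
The form $\omega_n$ represents $R_\infty \kappa$. We measure volumes on $X$ with $|\omega_2 \wedge \dots \wedge \omega_n|$.

The Tamagawa number of $\SL_n$ is $1$ (see \cite{Weil}). Hence for any $\O$-lattice $L' \subset V$ the group $\SL(L')$ has covolume $|d_E|^{(n^2-1)/2} \prod_{l=2}^n \zeta_E(l)$ in $\SL_n(\C)^\Sigma$, for the measure $|\eta \wedge \overline\eta|$ on each factor. Let $\theta'$ and $\theta''$ be the skew-hermitian and hermitian parts of $\theta$. Then $|\eta \wedge \overline\eta| = |\eta(\theta') \wedge \eta(2\theta'')|$, and $h^{-1}dh$ is conjugate to $-2\theta''$. After dividing by the volume of $\SU(n)^\Sigma$ we find that a torsion-free subgroup of index $r$ in $\SL(L')$ has covolume $r\mu_n$ in $X$, where
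\begin{align}
        \mu_n = \prod_{l=2}^n |d_E|^{l-1/2}\, \zeta_E(l) \left( \frac{(l-1)!}{(2\pi)^{2l-1}} \right)^{d}
        = \prod_{l=2}^n \frac{|\zeta_E^*(1-l)|}{(l-1)!^d}.
        \label{eq:mu}
\end{align}
The second equality is the functional equation. We put $\mu_1 = 1$.

\subsection{}

Let $\overline X$ be the Borel--Serre bordification \cite{BoSe}. It is a contractible manifold with corners on which $\SL_n(E)$ acts smoothly, and $\overline Y = \Gamma \bs \overline X$ is compact and orientable. Its open faces $e(W)$ of codimension one are contractible, and they are indexed by the proper nonzero subspaces $W \subset V$. For quadratic forms over $\Q$, results like the next one were obtained by Brown \cite{Brown}.

\begin{lemma}
        \label{lemma:extension}
        The form $P_l(h_\sigma^{-1}dh_\sigma)$ extends smoothly to $\overline X$. On $e(W)$ it restricts to the sum of the corresponding forms for $W$ and for $V/W$.
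\end{lemma}

\begin{proof}
        It suffices to consider the corner of the upper triangular group. Write $h = (\gamma\gamma^*)^{-1}$ with $\gamma = ua$, where $u$ is unipotent and $a$ is positive diagonal. The corner coordinates $r_1, \dots, r_{n-1} \ge 0$ are the inverses of the simple roots on the $\Q$-split part of $a$. The matrix $-h_\sigma^{-1}dh_\sigma$ is conjugate to $\Theta = \theta + \theta^*$, with $\theta = \gamma_\sigma^{-1}d\gamma_\sigma$.

        For $i < i'$ the entries $\Theta_{ii'}$ and $\Theta_{i'i}$ are smooth forms multiplied by $r_i \cdots r_{i'-1}$. The diagonal of $\Theta$ is smooth except for a term $\sum_i H_i \, d\log r_i$, where the constant matrix $H_i$ is scalar on each of the two blocks of sizes $i$ and $n-i$. So $P_l(\Theta)$ has at most logarithmic poles. Along $r_i = 0$ the matrix $\Theta$ is block diagonal. The residue there is a multiple of $\tr(H_i \Theta^{2l-2})$, which is zero. The extension is therefore smooth, and its restriction is given by Section \ref{sec:trace-forms}.
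\end{proof}

In particular $\omega_n$ restricts to zero on the boundary of $\overline X$.

\subsection{}
\label{sec:cusp-groups}

Let $\cW$ be a set of representatives for the $\Gamma$-orbits of lines and hyperplanes in $V$ (for $n = 2$ these are the same subspaces). For $W \in \cW$ let $\B_W \subset \SL_n$ be the subgroup that preserves $W$ and acts by scalars on $W$ and on $V/W$. Choose a complement of $L \cap W$ in $L$. It gives a decomposition
\begin{align*}
        S_W := \Gamma \cap \B_W = U_W \rtimes C_W,
\end{align*}
where the unipotent group $U_W$ is an $\O$-module of rank $n-1$, and $C_W \cong \Z^{d-1}$.

The quotient of $e(W)$ by the stabilizer $\Gamma_W$ fibers over $(\Gamma_W/S_W) \bs X_{n-1}$. The fiber $T_W$ is a closed aspherical manifold with fundamental group $S_W$, of dimension $2d(n-1) + d - 1 = m-1$. Let $v_W$ be the volume of the base, and put
\begin{align*}
        a_W = \frac{v_W}{[\SL_n(\O) : \Gamma]\, \mu_{n-1}}.
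\end{align*}
This number is rational, by commensurability.

\begin{prop}
        \label{prop:relative}
        For a natural orientation of the $T_W$ there is a class $Z \in H_m(\overline Y, \bigcup_W T_W; \Q)$ such that $\partial Z = \sum_W a_W [T_W]$ and $\int_Z \omega_n = \pm \mu_n/\mu_{n-1}$.
\end{prop}

\begin{proof}
        Let $\omega' = \omega_2 \wedge \dots \wedge \omega_{n-1}$. By Lemma \ref{lemma:extension} it vanishes on $e(W)$ if $2 \le \dim W \le n-2$. On the other faces it is the pullback of the volume form of $X_{n-1}$. We orient $T_W$ by means of $\omega'$ and the boundary orientation. Then any closed form $\alpha$ of degree $m-1$ near $\partial \overline Y$ satisfies
        \begin{align*}
                \int_{\partial \overline Y} \alpha \wedge \omega' = \sum_{W \in \cW} v_W \int_{T_W} \alpha.
        \end{align*}
        Divide $[\overline Y] \cap \omega' \in H_m(\overline Y, \partial\overline Y; \R)$ by $\pm[\SL_n(\O):\Gamma]\,\mu_{n-1}$. The resulting class has boundary $\sum a_W [T_W]$ in $H_{m-1}(\partial\overline Y)$, and $\omega_n$ takes the value $\pm\mu_n/\mu_{n-1}$ on it. It is rational, because $[\omega']/\mu_{n-1}$ is rational by \eqref{eq:mu}, Proposition \ref{prop:line} and Borel's theorem in the weights $l < n$. Represent it by a rational chain, and add a chain in $\partial \overline Y$ so that the boundary becomes exactly $\sum a_W T_W$. This does not change the integral of $\omega_n$.
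\end{proof}

We regard $Z$ as a homology class of $\Gamma$ relative to the subgroups $S_W$, and we write $[S_W]$ for $[T_W]$.

\subsection{}

The cusps can be filled by using a split torus. This argument is taken from Emery \cite[Sect.~5--6]{Emery}, where it serves to compare covolumes of hyperbolic lattices within a homology group of rank one; see also Goncharov \cite{Gonch}.

\begin{lemma}
        \label{lemma:fill}
        The class $[S_W]$ has zero image in $H_{m-1}(\Delta \cap \B_W, \Q)$.
\end{lemma}

\begin{proof}
        Let $z \in \Delta \cap \B_W$ act on the two summands of $L$ by $c$ and $c^{1-n}$. It commutes with $C_W$ and acts on the unipotent radical by $c^{\pm n}$. So conjugation by $z$ or $z^{-1}$ maps $S_W$ onto a subgroup of some finite index $r > 1$ in itself, and it multiplies $[S_W]$ by $r$. But conjugation acts trivially on the homology of $\Delta \cap \B_W$.
\end{proof}

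Hence the image of $Z$ in the homology of $\Delta$ relative to the $\Delta \cap \B_W$ comes from a class $\widehat Z \in H_m(\Delta, \Q)$, which we fix. Suppose that $\alpha$ is an $m$-cocycle on $\Delta$, and that $\alpha = d\lambda_W$ on each $\Delta \cap \B_W$. Then $(\alpha, (\lambda_W))$ is a relative cocycle, and
\begin{align}
        \langle \alpha, \widehat Z \rangle = \langle (\alpha, (\lambda_W)), Z \rangle.
        \label{eq:relative}
\end{align}
The invariant form $\omega_n$ defines such a relative class, since it vanishes on the faces $e(W)$. Thus $R_\infty\langle\kappa, \widehat Z\rangle = \int_Z \omega_n$, and with \eqref{eq:mu} we obtain
\begin{align}
        \langle \kappa, \widehat Z \rangle = \pm \frac{\zeta_E^*(1-n)}{(n-1)!^d \, R_\infty}.
        \label{eq:real-value}
\end{align}

\section{The $p$-adic volume cocycle}
\label{sec:local}

\subsection{}
\label{sec:thom}

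Let $F \subset \Qbar$ be a number field that contains all $\sigma(E)$. We take it large enough for $A$, its good model, its $\O$-action, its $c^2$-torsion points and the forms $\Omega_\sigma dz_\sigma$ to be defined over $F$. Let $k \subset \C_p$ be the completion of the maximal unramified extension of $F\Q_p$, with valuation ring $\oo$.

The $\Z_p$-module $M = \Hom_\O(L, \O_\Sigma) = \O_\Sigma^n$ has rank $g$. It carries the volume form $dx = \bigwedge_{\sigma, i} d\sigma(x_i)$. Let $\Lambda = \oo[[M]][1/p]$ be the algebra of bounded $k$-valued measures on $M$, and write $[x]$ for the Dirac measure at $x$. The group $G' = G \times c^{\Z_p}$ acts on $M$, the second factor by scalar multiplication. We put $\cM = \Lambda \otimes \det M$ and identify it with the space of measures by means of $dx$. So $G$ acts on $\cM$ in the natural way, and $c$ acts as $c^g$ times the push-forward.

Let $q_1, \dots, q_g$ be a basis of $M$. The Koszul complex of the elements $[q_i] - 1$ shows that $\Ext^i_\Lambda(k, \cM)$ is zero for $i \neq g$. For $i = g$ it is a line, with a canonical generator given by $1 \otimes q_1 \wedge \dots \wedge q_g$. This generator is invariant, so it lifts uniquely to $\Ext^g_{\Lambda[G']}(k, \cM)$, where $\Lambda[G']$ is the skew group ring. Forgetting the action of $\Lambda$ we get the \emph{Thom class} in $H^g(G', \cM)$.

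The same Koszul complex computes the continuous cohomology of $M$. Hence the generator comes from the continuous cohomology of $M \rtimes G'$ with values in the compact module $\Z_p[[M]] \otimes \det M$. We may therefore represent the Thom class by a continuous cocycle $\vartheta$ on $G'$ with values in that module.

\subsection{}
\label{sec:beta}

Write $M = \prod_{v \in \Sigma_p} M_v$, and call $x \in M_v$ \emph{primitive} if it maps $L_v$ onto $\O_v$. For each primitive coset of $p^2M_v$ choose $y \in L_v$ on which its elements take unit values. For $\sigma$ inducing $v$ we define, for $x$ in that coset,
\begin{align}
        \beta_\sigma(\gamma_1, \dots, \gamma_n)(x) = \frac{1}{(n-1)!}\,
        \sigma\left( \frac{\det(\gamma_1 y, \dots, \gamma_n y)}{x(\gamma_1 y) \cdots x(\gamma_n y)} \right),
        \label{eq:beta}
\end{align}
and we extend by zero to nonprimitive $x$. This is the rational function used by Sczech \cite{Sczech}. It measures the simplex with vertices $\gamma_i y/x(\gamma_i y)$ in the hyperplane $x = 1$. Hence $\beta_\sigma$ is a homogeneous $(n-1)$-cocycle of $G$ with values in continuous functions on $M_v$, and another choice of the vectors $y$ changes it by a continuous coboundary.

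Let $\beta$ be the cup product of all the $\beta_\sigma$. By integrating functions on $M$ against measures we obtain a continuous $m$-cocycle $\vartheta \cup \beta$ on $G$ with values in $k$. The next result is a noncommutative counterpart of the way in which the $p$-adic regulator arises in Colmez's residue formula \cite{Colmez}.

\begin{prop}
        \label{prop:local}
        In $H^m(\Delta, k)$ we have
        $[\vartheta \cup \beta] = \pm \prod_{v \in \Sigma_p}(1 - Nv^{-n}) \prod_{\sigma} b_{\sigma,p}$.
\end{prop}

\begin{proof}
        Let $\Lambda_0 \subset \Lambda$ be the algebra of $p^2M$. As a $\Lambda_0[G]$-module, $\cM$ is the direct sum of the spaces $\cM_a$ of measures on the cosets $a + p^2M$, and accordingly $\vartheta = \sum \vartheta_a$ on $G$. Put $\delta = dx(q_1, \dots, q_g)$. In the Koszul complex of the elements $[p^2q_i] - 1$ the canonical generator becomes
        \begin{align*}
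                \delta \prod_i \bigl(1 + [q_i] + \dots + [q_i]^{p^2-1}\bigr).
        \end{align*}
        So its component in each $\cM_a$ has total mass $\delta$.

        Fix $a$, and let $\cD^i$ be the continuous dual of the space of analytic $i$-forms on the open polydisc $|x - a| < 1$ (in the coordinates given by the $q_i$). The Poincar\'e lemma holds on this polydisc with a continuous homotopy. We thus have an exact sequence of $\Lambda_0[G]$-modules
        \begin{align}
                0 \to \cD^g \to \dots \to \cD^0 \to k \to 0,
                \label{eq:deRham}
        \end{align}
        and $dx$ gives a map $\cM_a \to \cD^g$. On $\cD^g$ the operator $[p^2q_i] - 1 = \exp(p^2\partial_i) - 1$ is the product of $\partial_i$ and an invertible series in $\partial_i$. The Koszul complex of $\cD^g$ is therefore isomorphic to $\cD^\bullet$. It follows that $\Ext^i_{\Lambda_0}(k, \cD^g) = 0$ for $i < g$, and that evaluation at $dx$ identifies $\Ext^g_{\Lambda_0[G]}(k, \cD^g)$ with $k$.

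        Under this identification the component at $a$ of the canonical generator is $\delta$. Integration over cubes maps the Koszul resolution to \eqref{eq:deRham}, so the class of \eqref{eq:deRham} is $\pm p^{2g}\delta$, the volume of the cube spanned by the $p^2q_i$. Likewise, integration over affine simplices maps the standard resolution of $G$ to \eqref{eq:deRham}. All these integrals converge, because the vertices lie in $a + p^2M$. We conclude that in $H^g(G, \cD^g)$ the cocycle $\vartheta_a$ has the same class as
        \begin{align}
                (\gamma_0, \dots, \gamma_g) \mapsto \pm p^{-2g} \int_{[\gamma_0 a, \dots, \gamma_g a]}.
                \label{eq:simplex}
        \end{align}

        If all components of $a$ are primitive, the values of $\beta$ on $a + p^2M$ extend analytically to the polydisc. The cup product of \eqref{eq:simplex} with $\beta$ is a locally analytic cocycle. We may scale $y$ so that $a(y) = 1$. After a conjugation by $\SL_n(\O_\Sigma)$, which acts trivially on Lie algebra cohomology, $y$ is the first basis vector and $a$ is the first coordinate. For each $\sigma$, differentiation of \eqref{eq:simplex} then gives the first row of $\theta$, and differentiation of \eqref{eq:beta} gives the rest of the first column. So the derivative of the cup product is $\pm p^{-2g}\bigwedge_\sigma \sigma(\nu)$, with a sign independent of $a$. There are $p^{2g}\prod_v(1 - Nv^{-n})$ such cosets, and the result follows from \eqref{eq:nu}.
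\end{proof}

\section{The Eisenstein class}
\label{sec:eis}

\subsection{}

The group $\Gamma$ acts on the abelian variety $\cA = A^n$ over $F$, which has dimension $g$, and it fixes every point of $\cA[c^2]$. Let $\cK$ be the canonical sheaf. For $D \subset \cA[c^2]$ with ideal sheaf $\cI_D$, there is an exact sequence of equivariant cohomology groups
\begin{align*}
        \Ext^{g-1}_\Gamma(\cI_D, \cK) \to \Ext^g_\Gamma(\O_D, \cK) \to H^g_\Gamma(\cA, \cK).
\end{align*}
The middle term is the space of functions $D \to F$, and we call the first map the \emph{residue}. Let $\phi = c^{2g}\, 1_{\{0\}} - 1_{\cA[c]}$. The following is the simplest case of the Eisenstein--Kronecker class of Kings and Sprang \cite{KS}.

\begin{lemma}
        There is a class $\cE \in \Ext^{g-1}_\Gamma(\cI_{\cA[c]}, \cK)$ with residue $\phi$.
\end{lemma}

\begin{proof}
        The space $H^g_\Gamma(\cA, \cK)$ has finite dimension, and on it $[c]_*[c]^* = c^{2g}$. So the trace $[c]_*$ is injective. It sends the class of each point of $\cA[c]$ to the class of $0$, and thus it kills the image of $\phi$.
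\end{proof}

The class $[c]^*\cE - \cE$ has residue $\phi' = \phi \circ [c] - \phi$, and $\phi'(0) = 0$. Hence it comes from a class $\cE' \in \Ext^{g-1}_\Gamma(\cI_{D'}, \cK)$, where $D' = \cA[c^2] \setminus \{0\}$.

\subsection{}
\label{sec:formal}

Over $\oo$ the $p$-divisible group of $A$ is the product of its parts at $\Sigma_p$ and at $\overline\Sigma_p$. The first has height $d$ and dimension $d$, and the second is \'etale. So the formal group of $A$ is a formal torus whose character group is free of rank one over $\O_\Sigma$. Choose a generator, and let $\varepsilon_\sigma$ be the eigencomponents of its logarithmic derivative. By the choice of the periods we have $\Omega_\sigma dz_\sigma = \Omega_{p,\sigma}\,\varepsilon_\sigma$ with $\Omega_{p,\sigma} \in \oo^\times$. Put $\Omega_p = \prod \Omega_{p,\sigma}$.

The character group of the formal group of $\cA$ is then $M$, and we get a flat equivariant morphism $\Spec \Lambda \to \cA$. It pulls back $\cK$ to $\cM$, and our trivialization of $\det M$ is the form $\bigwedge_{\sigma,i} \varepsilon_{\sigma,i}$. The class of the origin becomes the canonical generator of Section \ref{sec:thom}, and $[c]^*$ becomes the action of $c \in G'$. Since $c$ is prime to $p$, the preimage of $\cA[c^2]$ is defined by the augmentation ideal $I \subset \Lambda$. We obtain classes
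\begin{align*}
        \widehat\cE \in \Ext^{g-1}_{\Lambda[\Gamma]}(I, \cM)
        \quad\text{and}\quad
        \widehat\cE' \in H^{g-1}(\Gamma, \cM).
\end{align*}

\begin{prop}
        \label{prop:primitive}
        There are a cochain $\tau$ on $\Gamma$ with $d\tau = \vartheta$, and a continuous cochain $\rho$ on $G$, such that $\widehat\cE'$ is represented by $(c^{2g}-1)(c\tau - \tau + \rho)$.
\end{prop}

\begin{proof}
        Consider $\mathrm{R}\Hom_\Lambda(I, \cM)$ as a complex of $G'$-modules. By the sequence $0 \to I \to \Lambda \to k \to 0$ it is the cone of the morphism $k[-g] \to \cM$ given by $\vartheta$. Hence $\Ext^{g-1}_{\Lambda[\Gamma]}(I, \cM)$ is the group of pairs $(r, \tau)$ modulo coboundaries, where $r \in k$ is the residue and $\tau$ is a cochain on $\Gamma$ with $d\tau = r\vartheta$. The pairs with $r = 0$ form the subgroup $H^{g-1}(\Gamma, \cM)$. The central element $c$ acts by $(r, \tau) \mapsto (r, c\tau + r\rho)$, where $\rho$ is the standard homotopy between $\vartheta$ and $c\vartheta$. This homotopy is a finite sum of values of $\vartheta$, so it is continuous. It remains to write $\widehat\cE = (c^{2g}-1)(1, \tau)$.
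\end{proof}

\section{Evaluation at the cusps}
\label{sec:cusps}

\subsection{}

For $W \in \cW$ the map $S_W \to G$ factors through the pro-$p$ group
\begin{align*}
        S'_W = (U_W \otimes_\O \O_\Sigma) \rtimes (C_W \otimes \Z_p).
\end{align*}
This group is an iterated extension of $(n-1)d + d - 1 = g-1$ copies of $\Z_p$, so its continuous cohomology vanishes in degrees $\ge g$. We use this in two ways. First, since $m - 1 \ge g$,
\begin{align}
        \text{every continuous $(m-1)$-cocycle on $S'_W$ vanishes on $[S_W]$.}
        \label{eq:small}
\end{align}
Second, we can write $\vartheta = d\tau'_W$ with $\tau'_W$ continuous on $S'_W$. Then $e_W = \tau - \tau'_W$ is a $(g-1)$-cocycle on $S_W$ with values in $\cM$. We define
\begin{align*}
        J_W = \langle e_W \cup \beta, [S_W] \rangle.
\end{align*}

\begin{prop}
        \label{prop:stokes}
        We have $\langle \vartheta \cup \beta, \widehat Z \rangle = \sum a_W J_W$, where $W$ runs over the hyperplanes in $\cW$.
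\end{prop}

\begin{proof}
        The group $G \cap \B_W$ is an iterated extension of $g < m$ copies of $\Z_p$. On it we thus have $\vartheta \cup \beta = d\lambda_W$ with $\lambda_W$ continuous. On $\Gamma$ we have $\vartheta \cup \beta = d(\tau \cup \beta)$. So \eqref{eq:relative} gives
        \begin{align*}
                \langle \vartheta \cup \beta, \widehat Z \rangle
                = \sum_{W \in \cW} a_W \langle \tau \cup \beta - \lambda_W, [S_W] \rangle.
        \end{align*}
        Applying \eqref{eq:small} to $\tau'_W \cup \beta - \lambda_W$ we see that the last bracket is $J_W$. If $W$ is a line and $n \ge 3$, then all vectors $\gamma y$ with $\gamma \in \B_W$ lie in the span of $y$ and $W$. The determinant in \eqref{eq:beta} then vanishes, and $J_W = 0$.
\end{proof}

\subsection{}

From now on $W$ is a hyperplane. Choose a linear form $t: V \to E$ with kernel $W$ such that the ideal $\fa = t(L)$ is prime to $p$. Write $L = (L \cap W) \oplus \fa y_0$ with $t(y_0) = 1$. Let $dy$ be the volume form on the affine hyperplane $t = 1$ for which $dt \wedge dy = \det$. For $\gamma \in \B_W$ put $\chi(\gamma) = t(\gamma y_0)$ and $\bar\gamma = \gamma y_0/\chi(\gamma)$. We define polynomials in $x$ by
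\begin{align*}
        \beta^{(j)}_\sigma(\gamma_1, \dots, \gamma_n)(x)
        = \sigma\left( \int_{[\bar\gamma_1, \dots, \bar\gamma_n]} x(y)^{j-n} \, dy \right).
\end{align*}
When all $\gamma_i$ and $x$ are translated by $\gamma$, this expression is multiplied by $\sigma(\chi(\gamma))^{-j}$. Up to this twist it is a cocycle. Since $N_\Sigma^j$ is trivial on units, the cup product $\beta^{(j)}$ of the $\beta^{(j)}_\sigma$ is a continuous cocycle on $S'_W$ without twist. Its values are homogeneous polynomials of degree $(j-n)d$ on $M$.

\begin{lemma}
        \label{lemma:congruence}
        $J_W = \lim_j \,\langle e_W \cup \beta^{(j)}, [S_W] \rangle$.
\end{lemma}

\begin{proof}
        Fix $v \in \Sigma_p$, of degree $d_v$ over $\Q_p$, and let $B_v$ be the factor at $v$ of $G \cap \B_W$. Let $\ell = \O_v t \subset M_v$. If $x \in M_v \setminus \ell$, then $x$ is nonzero on $W$. An element of $B_v$ that fixes $x$ is thus unipotent, and the stabilizer of $x$ is isomorphic to $\Z_p^{(n-2)d_v}$.

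        Fix $N \ge 1$, and write $C(\cdot)$ for locally constant functions with values in $\oo/p^N$. For an invariant compact open set $Q \subset M_v \setminus \ell$, the continuous cohomology $H^i(B_v, C(Q))$ is the group of sections of a sheaf on the profinite set $B_v \bs Q$. By Shapiro's lemma its stalks are the cohomology groups of the stabilizers. So it vanishes for $i > (n-2)d_v$. Passing to the limit over $Q$ we find that the restriction
        \begin{align}
                H^{(n-1)d_v}(B_v, C(M_v)) \to H^{(n-1)d_v}(B_v, C(\ell))
                \label{eq:restriction}
        \end{align}
        is injective on continuous cohomology.

        The only denominator in $\beta^{(j)}_\sigma$ is $(j-1)\cdots(j-n+1)$, which has the same valuation as $(n-1)!$ for large $j$. Hence $(n-1)!\,\beta_\sigma$ and $(n-1)!\,\beta^{(j)}_\sigma$ can be reduced modulo $p^N$, and for large $j$ the twist becomes trivial. In \eqref{eq:beta} we may take $y = y_0$ for the cosets that meet $\ell$, since this does not affect $J_W$. At a point $x = st$ of $\ell$, both cochains are then multiples of $\sigma(\det(\bar\gamma_1, \dots, \bar\gamma_n))$. For the first the factor is $\sigma(s)^{-n}$ if $s$ is a unit, and $0$ otherwise. For the second it is $\sigma(s)^{j-n}$. These agree modulo $p^N$ for large $j$.

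        By \eqref{eq:restriction} the cup products over the $\sigma$ that induce $v$ are cohomologous modulo $p^N$. Taking the product over $v$, we see that on $S_W$ the cocycle $(n-1)!^d(\beta - \beta^{(j)})$ is the sum of a coboundary and of $p^N$ times an integral cochain. Only finitely many values of $e_W$ occur on a fixed cycle representing $[S_W]$, and they are bounded measures. The lemma follows.
\end{proof}

\subsection{}

The pairing with a polynomial cocycle can be computed over $\C$. The computation is that of the constant term of an Eisenstein class, as in Harder \cite{Harder}. Explicit representatives of the Eisenstein--Kronecker class are given in \cite[Sect.~3]{KS}; we only need its high derivatives, for which a direct argument is available. We write $\cA(\C) = V_\R/L$ with $V_\R = (\C^n)^\Sigma$, and we view $\phi'$ as a function on $V$. Put
\begin{align*}
        \Pi_j = (j-n)!^d \,(2\pi i)^{(n-1)d}\, \Omega^{-j}.
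\end{align*}

\begin{prop}
        \label{prop:constant-term}
        For large $j$ we have the equality of algebraic numbers
        \begin{align*}
                \Omega_p^{-j} \langle \widehat\cE' \cup \beta^{(j)}, [S_W] \rangle
                = \pm \Pi_j \sum_{\lambda \in S_W \bs (V \setminus W)} \phi'(\lambda)\, N_\Sigma(t(\lambda))^{-j},
        \end{align*}
        with a sign that depends neither on $j$ nor on $W$.
\end{prop}

\begin{proof}
        The moments of a measure are the derivatives at $0$ of the corresponding function on the formal torus. More precisely, $\sigma(x_i)$ corresponds to the vector field $(\Omega_{p,\sigma}/\Omega_\sigma)\,\partial/\partial z_{\sigma,i}$. Moreover $dz = (\Omega_p/\Omega)^n \bigwedge \varepsilon_{\sigma,i}$. So the left hand side lies in $F$, and it equals $\Omega^{-j}$ times the following complex number: trivialize $\cK$ by $dz$, read the values of $\beta^{(j)}$ as differential operators in $z$, apply them to $\cE'$ at $z = 0$, and evaluate on $[S_W]$.

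        \emph{A kernel.} Write the points of $V_\R$ as $w + sy_0$ with $w \in W_\R$, using coordinates on $W$ in which $dy$ is the standard form. For $u \in W_\R$ and $r \in \R_{>0}^\Sigma$ with $\prod r_\sigma = 1$, consider the hermitian form
        \begin{align*}
                h_{u,r}(w + sy_0) = \sum_\sigma r_\sigma^{-1/(n-1)} |w_\sigma - s_\sigma u_\sigma|^2 + r_\sigma |s_\sigma|^2.
        \end{align*}
        These forms make up an $S_W$-stable manifold $\widetilde T \subset X$, which we identify with the universal cover of $T_W$. The $S_W$-equivariant cohomology of holomorphic functions on an invariant open set $Q \subset \cA(\C)$ is computed by the invariant forms on $Q \times \widetilde T$ that involve no $dz$, with differential $\bar\partial + d_{\widetilde T}$.

        Let $\xi = h_{u,r}(\cdot, z)$, a linear form that depends antiholomorphically on $z$. Define
        \begin{align*}
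                \Phi(z) = \int_{\varrho > 0} e^{-\varrho\,\xi(z)} \, d(\varrho\xi_1) \wedge \dots \wedge d(\varrho\xi_g),
        \end{align*}
        where the integral is along the variable $\varrho$. This is a closed invariant $(g-1)$-form on $(V_\R \setminus \{0\}) \times \widetilde T$. For a fixed metric it is the Bochner--Martinelli kernel, normalized so as to represent $\pm 1/(z_1 \cdots z_g)$; see \cite[Ch.~5, Sect.~1]{GH}. For $l > g$ the series of $l$-th holomorphic derivatives
        \begin{align*}
                \Phi_l(z) = \sum_{\lambda \in V} \phi'(\lambda)\, \partial^l \Phi(z - \lambda)
        \end{align*}
        converges absolutely. It defines an equivariant class on $\cA(\C) \setminus D'$ with values in $\Sym^l V_\R^*$.

        \emph{Comparison with $\cE'$.} Local cohomology at $D'$ is concentrated in degree $g$, so the image of a class in it can be read off for a fixed metric. Hence for the right sign $\partial^{g+1}\cE' \mp \Phi_{g+1}$ extends to a class in $H^{g-1}_{S_W}(\cA(\C), \O_\cA \otimes \Sym^{g+1} V_\R^*)$. This space has finite dimension. Let $[c]^*$ act on it through $\O_\cA$; the eigenvalues are among $1, c, \dots, c^g$. On the other hand $[c]^*$ multiplies the Taylor coefficient of order $i$ at $0$ by $c^i$. So all Taylor coefficients of order $i > g$ vanish on this space. For $l > 2g+1$ the value of $\partial^l\cE'$ at $0$ is therefore the class of $\pm\Phi_l(0)$.

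        \emph{Unfolding.} By its definition $\beta^{(j)}$ is represented on $\widetilde T$ by the closed form $\bigwedge_\sigma \partial_{(y_0+u)_\sigma}^{\,j-n} \, du_\sigma$, where $du_\sigma$ has top holomorphic degree. So we may compute $\Phi$ modulo the holomorphic differentials of $u$, and thus in the unimodular frame in which $y_0$ is replaced by $y_0 + u$. Take $z = -\lambda = w + sy_0$, and put $w' = w - su$. In that frame $\varrho\xi$ has the coordinates $(\varrho'_\sigma \overline{w'_\sigma},\, \varrho_\sigma \overline{s_\sigma})$, where $\varrho_\sigma = \varrho r_\sigma$ and $\varrho'_\sigma = \varrho r_\sigma^{-1/(n-1)}$.

        If $s = 0$ the last coordinates vanish identically, so $\lambda$ does not contribute. On the other vectors $S_W$ acts freely, and the contribution of an orbit is an integral over all $u$ and all $(\varrho_\sigma) \in \R_{>0}^\Sigma$. The $\varrho'_\sigma$ are functions of $(\varrho_\sigma)$, so their differentials drop out. Since $du_\sigma = \pm s_\sigma^{1-n} dw'_\sigma$, the integrand is up to sign
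        \begin{align*}
                \bigwedge_\sigma s_\sigma^{1-n}
                \Bigl( e^{-\varrho'_\sigma |w'_\sigma|^2} (\varrho'_\sigma)^{n-1} \, d\overline{w'_\sigma} \wedge dw'_\sigma \Bigr)
                \wedge \Bigl( e^{-\varrho_\sigma |s_\sigma|^2} (\varrho_\sigma \overline{s_\sigma})^{j-n}\, \overline{s_\sigma} \, d\varrho_\sigma \Bigr).
        \end{align*}
        The first bracket integrates to $\pm(2\pi i)^{n-1}$, and the second to $(j-n)!\, s_\sigma^{n-1-j}$. The integral is thus $\pm (j-n)!^d (2\pi i)^{(n-1)d} N_\Sigma(s)^{-j}$, which proves the formula.

        The sign does not depend on $j$, since $j$ is even. It does not depend on $W$, since $\SL_n(E)$ permutes the forms $t$ transitively and respects the orientations of Proposition \ref{prop:relative}.
\end{proof}

\subsection{}

For $\lambda \in L \setminus W$ the integral ideal $\fb(W, \lambda) = t(\lambda)\fa^{-1}$ is independent of the choice of $t$.

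\begin{cor}
        \label{cor:cusp}
        With a sign independent of $W$, we have
        \begin{align*}
                J_W = \pm \lim_j \; \Pi_j \sum_{\lambda \in S_W \bs (L \setminus W)} \psi_j(\fb(W, \lambda))^{-1}.
        \end{align*}
\end{cor}

\begin{proof}
        By Proposition \ref{prop:primitive}, the restriction of $\widehat\cE'/(c^{2g}-1)$ to $S_W$ is the sum of $(c-1)e_W$ and of the cocycle $(c-1)\tau'_W + \rho$, where $c$ acts as an element of $G'$. The latter cocycle is continuous on $S'_W$, so by \eqref{eq:small} it does not contribute to the pairing with $\beta^{(j)}$. On moments of degree $(j-n)d$ the element $c$ acts by $c^{jd}$. Hence
        \begin{align*}
                \langle \widehat\cE' \cup \beta^{(j)}, [S_W] \rangle
                = (c^{2g}-1)(c^{jd}-1) \langle e_W \cup \beta^{(j)}, [S_W] \rangle.
        \end{align*}
        Replacing a function $f(\lambda)$ by $f(c\lambda)$ multiplies the sum in Proposition \ref{prop:constant-term} by $c^{jd}$. So the sum for $\phi'$ is $(c^{jd}-1)(c^{2g}-c^{jd})$ times the sum for the characteristic function of $L$. Therefore
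        \begin{align*}
                \langle e_W \cup \beta^{(j)}, [S_W] \rangle
                = \pm \frac{c^{2g}-c^{jd}}{c^{2g}-1} \cdot \frac{\Omega_p^j}{\psi_j(\fa)} \cdot
                \Pi_j \sum_{\lambda \in S_W \bs (L \setminus W)} \psi_j(\fb(W, \lambda))^{-1}.
        \end{align*}
        Both fractions tend to $1$, and we conclude by Lemma \ref{lemma:congruence}.
\end{proof}

\section{End of the proof}
\label{sec:end}

\subsection{}

It remains to add the contributions of the cusps.

\begin{lemma}
        \label{lemma:count}
        For a nonzero ideal $\fb \subset \O$, let $n_W(\fb)$ be the number of $S_W$-orbits of vectors $\lambda \in L \setminus W$ with $\fb(W, \lambda) = \fb$. Then $\sum a_W\, n_W(\fb) = N\fb^{\,n-1}$, where $W$ runs over the hyperplanes in $\cW$.
\end{lemma}

\begin{proof}
        Consider all pairs $(W, \lambda)$ with $\fb(W, \lambda) = \fb$. The stabilizer of such a pair, in $\Gamma$ or in $\SL_n(\O)$, is a lattice in $\SL(W_\R)$. We normalize covolumes so that $\SL(L \cap W)$ has covolume $\mu_{n-1}$.

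        The orbit $\Gamma_W\lambda$ splits into $[\Gamma_W : S_W\Gamma_{W,\lambda}]$ orbits of $S_W$, and the product of this index with $v_W$ is the covolume of $\Gamma_{W,\lambda}$. Thus $\sum v_W n_W(\fb)$ is the sum of the covolumes of the stabilizers over the $\Gamma$-orbits of pairs. This is $[\SL_n(\O):\Gamma]$ times the same sum for $\SL_n(\O)$. We have to show that the latter is $N\fb^{\,n-1}\mu_{n-1}$.

        A pair amounts to a surjection $f: L \to \fb^{-1}$ together with a vector $\lambda \in f^{-1}(1)$. By Steinitz's theorem the kernels of any two such surjections are isomorphic. They have automorphisms of any unit determinant, so $\SL_n(\O)$ is transitive on the surjections. If $L'$ is the kernel of $f$, the stabilizer of $f$ is $\fb L' \rtimes \SL(L')$. Its normal subgroup $\fb L'$ acts freely on $f^{-1}(1)$ by translations, with $N\fb^{\,n-1}$ orbits, and $\SL(L')$ permutes them. The sum of the covolumes is therefore $N\fb^{\,n-1}\mu_{n-1}$.
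\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
        We evaluate $\vartheta \cup \beta$ on $\widehat Z$ in two ways. Proposition \ref{prop:stokes}, Corollary \ref{cor:cusp} and Lemma \ref{lemma:count} show that the numbers \eqref{eq:Lj} converge, and that
        \begin{align*}
                \langle \vartheta \cup \beta, \widehat Z \rangle
                = \pm \lim_j \; \Pi_j \sum_{\fb} \frac{N\fb^{\,n-1}}{\psi_j(\fb)} = \pm \lim_j \cL_j.
        \end{align*}
        Propositions \ref{prop:local} and \ref{prop:line}, together with \eqref{eq:real-value}, give
        \begin{align*}
                \langle \vartheta \cup \beta, \widehat Z \rangle
                = \pm \prod_{v \in \Sigma_p}(1 - Nv^{-n}) \cdot R_\Sigma \cdot \frac{\zeta_E^*(1-n)}{(n-1)!^d\, R_\infty}.
        \end{align*}
        The theorem now follows from \eqref{eq:def-zeta}.
\end{proof}

\end{document}
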